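# $L^2$ holomorphic forms on the coverings of a projective manifold

Claude

*Autonomous unpublished manuscript*

## Introduction.

Atiyah [A] expresses $\chi(X,K_X)$ through the $L^2$ holomorphic forms on any Galois covering of a compact Kähler manifold $X$. Gromov [G] deduced that $\chi(X,K_X)>0$ when $X$ is Kähler hyperbolic. Kollár [K] asked what remains true when the covering group is only *generically large*, that is, when every positive-dimensional subvariety through a very general point has a fundamental group with infinite image in it.

For abelian groups, Green–Lazarsfeld [GL] proved that $\chi(X,K_X)\ge0$. Ein–Lazarsfeld [EL] proved that equality forces the Albanese image to be fibred by tori, and that equality occurs for some varieties of general type. Deng–Wang [DW] proved the weak inequality for linear groups (see the survey [De]). For arbitrary groups, the $L^2$ cohomology of Campana–Demailly [CD] and Eyssidieux [E] provides sections after twisting by a positive line bundle. Our purpose is to obtain sections of $K_X$ itself.

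For a subvariety $Z$, let $\Gamma_Z$ be the image, in the covering group $\Gamma$, of the fundamental group of a desingularization of $Z$.

**Theorem.** *Let $X$ be a complex projective manifold of dimension $n\ge1$, and let $\widetilde X\to X$ be a connected Galois covering with group $\Gamma$. At least one of the following holds.*

*(a) $\widetilde X$ carries a nonzero $L^2$ holomorphic $n$-form, and none of lower degree. In particular $\chi(X,K_X)>0$.*

*(b) $X$ has a rational fibration whose general fibre $Z$ has positive dimension and virtually nilpotent group $\Gamma_Z$.*

Thus, if $\Gamma$ is generically large and has no normal subgroup $\mathbb Z^k$ with $k\geq1$, then $\chi(X,K_X)>0$ and $X$ is of general type. Neither linearity nor residual finiteness is assumed. The main point is that the level sets of a pluripotential extremal function on $\widetilde X$ are approximate groups, and that a Monge–Ampère energy estimate makes them nilpotent (§ 3).

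The closest earlier work is the proof of the abelianity conjecture in [O]. It shows that zero lies in the spectrum on $(p,0)$-forms for some $p$, which does not by itself give an $L^2$ holomorphic form. Its repeated localization of a nonzero cohomology class suggested § 5. The use of image germs in 6.1 and of Shalom's theorem in 7.5 also follows [O]. The weights of § 4 are of Donnelly–Fefferman type [DF].

## § 1. Almost holomorphic sections.

**1.0. Conventions.** If $\Gamma$ is finite, (b) holds, so $\Gamma$ is infinite in §§ 2–6. Fix a Kähler form $\omega$ with integral class, and a connected open set $B\Subset\widetilde X$ with $\Gamma B=\widetilde X$. The translates of $B$ are called *cells*. We write $\gamma h=h\circ\gamma^{-1}$ and $dd^c=i\partial\bar\partial$. A function $u$ is *$t$-psh* if $dd^cu\ge-t\omega$.

Our objects depend on a parameter $\varepsilon$ running through a sequence $\varepsilon_i\le2^{-i}$. We pass to subsequences, diagonally if necessary, without notice. Put $\ell=\log(1/\varepsilon)$. A quantity is

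- *negligible* if it is $O(\varepsilon^c)$ for some $c>0$;
- *moderate* if it is $O(\varepsilon^{-c})$ for every $c>0$;
- *appreciable* if its inverse is moderate.

After extraction, a nonnegative quantity is either negligible or appreciable. Constants $C,c,a$ do not depend on $\varepsilon$.

Let $u\le0$ be $C$-psh on $\widetilde X$, and let $B',B''$ be compact. The mean value inequality and Skoda's uniform integrability theorem [GZ] give
$$\int_{B'}|u|\le C'\big(1+\inf_{B''}|u|\big),\tag{1}$$
$$\operatorname{vol}\big(B\cap\{u<-M\}\big)\le C'e^{-M/C'}\quad\text{if }\sup_Bu\ge-1.\tag{2}$$

**1.1. Definition.** *Let $E$ be a fixed hermitian holomorphic bundle on $X$, and $V$ a flat unitary Hilbert bundle. A section $\sigma$ of $E\otimes V$, on $X$ or on $\widetilde X$, is* almost holomorphic *if all its derivatives are uniformly moderate and, for one $c>0$, all derivatives of $\bar\partial\sigma$ are $O(\varepsilon^c)$. Order zero is included.*

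**1.2. Lemma.** *Let $\sigma$ be almost holomorphic.*

*a) On $X$: if $\sup|\sigma|$ is appreciable, then $\{|\sigma|\le\varepsilon^c\}$ has negligible measure for every $c>0$. Hence a section which is negligible on a set of appreciable measure is negligible.*

*b) On $\widetilde X$: there is $C$ such that, for small $c$, if $|\sigma|\ge\varepsilon^c$ at one point of a cell, then $|\sigma|\ge\varepsilon^{Cc}$ on three quarters of that cell. If $\sigma$ is negligible on $B$, it is negligible on every compact set.*

**Proof.** For $c_*>0$ small, $\log(|\sigma|^2+\varepsilon^{c_*})$ is $C$-psh, because the terms containing $\bar\partial\sigma$ tend to zero. Subtract its supremum. Then apply (2) for a), and (1) for b). ∎

**1.3.** Let $A$ be a line bundle, and $s$ an almost holomorphic section of $A\otimes V$ on $X$ with appreciable supremum. The *covectors of $s$* at $x$ are the $(1,0)$-forms $\langle\nabla s,e\rangle$, where $e\perp s(x)$ and $|e|\le1$. The *rank* of $s$ is the largest $r$ for which
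$$s\wedge\Lambda^r\nabla s\in\Omega^r\otimes A^{r+1}\otimes\Lambda^{r+1}V$$
is not negligible.

**1.4. Lemma.** *Let $\varphi:X\dashrightarrow Y$ be a fibration. Fix a closed ball on which $\varphi$ is a submersion. Suppose that, outside a negligible subset of this ball, the covectors of $s$ and the unit conormal vectors of the fibres lie negligibly close to one hyperplane of $T_x^*X$.*

*Then the fibres have positive dimension. On a desingularization $Z$ of almost every fibre, $s$ has appreciable supremum and rank less than $\dim Z$.*

**Proof.** Let $k=\dim Y$, and let $\eta$ be a nonzero rational $k$-form on $Y$. After twisting by its poles, $s\wedge\Lambda^{n-k}\nabla s\wedge\varphi^*\eta$ is negligible by 1.2 a). This gives $k<n$ and the bound on the rank. By 1.2 a) and Borel–Cantelli, $|s(x)|$ is appreciable for almost every $x$. ∎

## § 2. Extremal functions.

**2.1. Lemma.** *For every finite $\Sigma\subset\Gamma$ there is a continuous $\varepsilon$-psh function with values in $[-1,0]$, equal to $-1$ on $\Sigma B$, and supported in $O(\varepsilon^{-n}|\Sigma|)$ cells.*

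**Proof.** Take an ample bundle whose lift is generated by its $L^2$ sections ([CD], 4.2). Its Bergman function $b$ is positive and $\Gamma$-invariant. Let $b'$ be the Bergman function of the sections vanishing to order $t$ on $\Sigma x_0$, where $x_0\in B$. Then $\int(b-b')\le Ct^n|\Sigma|$.

The function $\phi=\log(b'/b)\le0$ is $C$-psh, with Lelong numbers at least $t$ on $\Sigma x_0$. By (1), $\phi\le-t/C$ on $\Sigma B$ for large $t$. Outside $O(t^n|\Sigma|)$ cells, the Cauchy estimates make $b-b'$ small in $C^2$, so $\phi$ is bounded in $C^2$. Cut $\phi$ off there, divide by $t/C$, and take the maximum with $-1$. Finally take $t$ to be a large multiple of $1/\varepsilon$. ∎

**2.2.** For $f\le0$ smooth with compact support, let $\operatorname{env}(f)$ be the largest $\varepsilon$-psh function below $f$. It has compact support by 2.1. It is continuous, by the regularization theorem of [BK] and Dini's lemma. Its Monge–Ampère measure is carried by $\{\operatorname{env}(f)=f\}$ [GZ].

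Fix such an $f_0\ge-1$, equal to $-1$ on $B$, and put
$$u=u_\varepsilon=\operatorname{env}(f_0),\qquad w=w_\varepsilon=-u_\varepsilon .$$
The function $w_\varepsilon$ increases as $\varepsilon$ decreases. By Richberg's theorem, $u$ is a uniform limit of smooth $\varepsilon$-psh functions with values in $[-1,0]$, supported in $O(\varepsilon^{-C})$ cells. When we differentiate $w$, we use such an approximation, close enough for the error to be irrelevant.

Set
$$F(\varepsilon,t)=\{\gamma:\ w_\varepsilon\ge t\text{ on }\gamma B\},\qquad F_c=F(\varepsilon,\varepsilon^c),\qquad G_c=F_c\cup F_c^{-1}.$$
Let $t\ge\sqrt\varepsilon$. By (1), $F(\varepsilon,t)g\subset F(\varepsilon,t/C_g)$ for each $g\in\Gamma$. In particular, every fixed $g$ eventually lies in $F_c$. By (2), for every $K$,
$$\operatorname{vol}\big(\{w>t\}\setminus F(\varepsilon,t/\ell^2)B\big)=O(\varepsilon^K).\tag{3}$$

**2.3. Proposition.** *After extraction, and replacement of $\varepsilon$ by $\varepsilon^{a}$ for any $a\ge1$ outside a countable set, the following holds. There is an appreciable $\tau\le1$ such that, with $v=|F(\varepsilon,\tau)|=O(\varepsilon^{-n})$:*
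$$\text{for all }j\text{ and }\eta>0\text{ there is }c>0\text{ with }\ |G_c^{\,j}|\le\varepsilon^{-\eta}v.\tag{4}$$

Such a sequence is called *regular*.

**Proof.** If $\gamma\in F(\varepsilon,t)$, then $w_\varepsilon\ge t/C$ on $\gamma\operatorname{supp}f_0$. Extremality gives $w_\varepsilon\ge(t/C)\,\gamma w_{C\varepsilon/t}$. Hence
$$F(\varepsilon,t)\,F(C\varepsilon/t,t')\subset F(\varepsilon,tt'/C),\qquad F_c^3\subset F(\varepsilon^{1+4c},\varepsilon^{4c}).$$
By Helly's theorem we may assume that $e(a,c)=\lim\ell^{-1}\log|F(\varepsilon^a,\varepsilon^c)|$ exists for all $a$ and all rational $c>0$. It is nondecreasing in both variables. Take for $a$ a continuity point of $e(a,0^+)$.

After rescaling, $|F_c|$ and $|F_c^3|$ have the same limiting exponent as $c\to0$. By Ruzsa's triangle inequality, so does $|G_c^j|$. Take $\tau=\varepsilon^{c(\varepsilon)}$ with $c(\varepsilon)\to0$ slowly. ∎

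**2.4.** Assume that the sequence is regular. Let $\zeta^0=\chi_0(w/\tau)$, where $\chi_0$ is smooth with values in $[0,1]$, equal to $0$ below $1/2$ and to $1$ above $1$. Let $\zeta$ be the product of $\zeta^0$ and a cutoff with bounded derivatives, equal to $1$ on $F(\varepsilon,\tau/2\ell^2)B$ and supported within bounded distance of this set.

For every $c$, the cells meeting $\operatorname{supp}\zeta$ eventually belong to $F_c$. Their number is therefore a moderate multiple of $v$. By (3), $\zeta=\zeta^0$ above the complement of a subset of $X$ whose measure is $O(\varepsilon^K)$ for all $K$.

Consider the form on $X$
$$Q=v^{-1}\sum_\gamma i\,\partial(\gamma\zeta)\wedge\bar\partial(\gamma\zeta).$$
Let $q_1\ge\dots\ge q_n\geq 0$ be its eigenvalues, and $\sigma_j(Q)$ their elementary symmetric functions. We have
$$i\partial\zeta\wedge\bar\partial\zeta\le C\tau^{-2}\big(\omega+dd^c(1-w)^2\big).$$
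By the Chern–Levine–Nirenberg inequalities, each $\int_X\sigma_j(Q)$ is moderate.

After extraction there is an integer $m=m(\Gamma)\in[0,n]$ such that:

- $q_m$ is appreciable on a set of appreciable measure, if $m>0$;
- $q_{m+1}$ is negligible outside a set of negligible measure, if $m<n$.

By Hölder's inequality,
$$\sigma_{m+1}(Q)^{1/2}\ \text{ is negligible in }L^p(X)\text{ for every }p<2.\tag{5}$$

## § 3. Nilpotent structure of the level sets.

**3.0.** A subgroup $H\subset\Gamma$ is *commensurated* if it is commensurable with all its conjugates. We use [BGT], Corollary 11.2, in the following form.

*For every $K$ there is $K'$ with this property: if $S\ni1$ is finite and symmetric, and $|S^{2k}|\le K|S^k|$ for one $k\ge K'$, then $\langle S\rangle$ is virtually nilpotent, of Hirsch length at most $K'$.*

For $\phi\le0$ bounded, $\varepsilon$-psh and compactly supported, put $\omega_\phi=\varepsilon\omega+dd^c\phi$ and
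$$\mathcal E(\phi)=\sum_{j=0}^n\int(-\phi)\,\omega_\phi^j\wedge(\varepsilon\omega)^{n-j}.$$
The usual integrations by parts [GZ] show that $\mathcal E$ is convex and decreasing, and that the term $j=n$ is the largest.

**3.1. Theorem.** *Assume that the sequence is regular. There is $h_0$ with the following property. For every $\eta>0$ there are $c>0$ and a subgroup $H=H_\varepsilon$ such that:*

- *$H$ is commensurated, finitely generated and virtually nilpotent, of Hirsch length at most $h_0$;*
- *$G_c^2$ is covered by at most $\varepsilon^{-\eta}$ left cosets of $H$.*

**Proof.** Let $\delta$ be a small fixed power of $\varepsilon$. Choose $G=G_c$ with $|G^{10}|\le v/\delta$. The exponents $C$ below depend only on $n$.

*Step 1. A vector of $\ell^2(\Gamma)$.* The map
$$\xi(x)=v^{-1/2}\big((\gamma\zeta)(x)\big)_{\gamma\in\Gamma}$$
is equivariant. For $x\in B$, it has norm at least $1$ and support in $G$. Its Dirichlet integral over $B$ is moderate.

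Apply the Poincaré inequality on a ball of radius $\delta^2$ where the mean of $|d\xi|^2$ is moderate. We obtain a value $\xi_0=\xi(x_0)$ and a set $E\subset B$ of measure at least $\delta^{5n}$, such that $\|\xi-\xi_0\|\le\delta$ on $E$ and $\zeta=\zeta^0$ on $\Gamma E$.

*Step 2. If $g_1,\dots,g_M\in G$ and the vectors $g_j\xi_0$ are $10\delta$-separated, then $M\le\delta^{-C}$.* Put
$$\Xi=v^{-1/2}(\gamma\zeta^0)_{\gamma\in G^2},\qquad \psi_j=\delta^5\chi_1\big(\|\Xi-g_j\xi_0\|^2/\delta^2\big),$$
where $\chi_1$ is a cutoff equal to $1$ on $[0,1]$ and to $0$ beyond $4$. The $\psi_j$ have disjoint compact supports, and $\psi_j=\delta^5$ on $g_jE$.

Let $U$ be the mean of $\gamma(u/2+u^2/8)$ over $\gamma\in G^2$. Then
$$\omega_U\ge\tfrac12\varepsilon\omega+\frac1{4|G^2|}\sum_{\gamma\in G^2}\gamma\big(\omega_u+i\partial u\wedge\bar\partial u\big).$$
The entries of $\Xi$ and of $g_j\xi_0$ are at most $v^{-1/2}$. The chain rule therefore gives
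$$\pm dd^c\psi_j\le C\delta^3\tau^{-2}\,\frac{|G^2|}{v}\,\omega_U\le\omega_U .$$

On $\operatorname{supp}\psi_j$ we have $\|\Xi\|\ge1/2$. So at least $v/4$ of the $\gamma w$ exceed $\tau/2$ there, and $-U\ge\delta^2$. Since $U$ dominates the mean of the $\gamma u$,
$$\sum_j\int_{\psi_j>0}\omega_U^n\le\delta^{-2}\mathcal E(U)\le\delta^{-2}\mathcal E(u).\tag{6}$$

Let $L=\delta^{-5n-6}$ and $\phi_j=\operatorname{env}(-L\psi_j)$. Then $\int_{g_jB}|\phi_j|\ge1/\delta$. By (1), $\phi_j\le g_jf_0$, and hence $\phi_j\le g_ju$.

On the contact set, $\phi_j+LU$ equals its majorant $L(U-\psi_j)$. Demailly's inequality for the Monge–Ampère measure of a maximum [GZ] gives $\omega_{\phi_j}^n\le(4L)^n\omega_U^n$ on that set. Thus
$$\mathcal E(u)\le\mathcal E(\phi_j)\le(n+1)\,L\,(4L)^n\int_{\psi_j>0}\omega_U^n .$$
Sum over $j$ and use (6). Since $\mathcal E(u)>0$, the claim follows.

*Step 3. Nilpotency.* Let $S=\{\gamma:\|\gamma\xi_0-\xi_0\|\le10\delta\}$. By Step 2, $G$ is covered by $\delta^{-C}$ left translates of $S$. So $|S|\ge\delta^Cv$.

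If $k\le\delta^{-1/2}$ and $\gamma\in S^k$, the supports of $\gamma\xi_0$ and $\xi_0$ meet. Hence $S^k\subset G^2$. Some $k\ge\delta^{-1/4}$ therefore satisfies $|S^{2k}|\le2^C|S^k|$. By 3.0, $\langle S\rangle$ is virtually nilpotent, with Hirsch length bounded independently of $\delta$.

*Step 4. Commensuration.* Call a subgroup *$\eta$-large* if $\varepsilon^{-\eta}$ of its left cosets cover $F(\varepsilon,\tau)$. For rational $\eta>0$, let $h(\eta)$ be the least Hirsch length of a finitely generated, virtually nilpotent, $\eta$-large subgroup. We may assume that it is independent of $\varepsilon$. It is monotone, and bounded by Step 3. Hence it is constant for small $\eta$.

Let $H$ realize $h(\eta)$, and take $c$ with $|G_c^6|\le\varepsilon^{-\eta}v$. Then $|G_c^2\cap H|\ge\varepsilon^\eta v$. For a generator $g$ of $\Gamma$, it follows that $|G_c^4\cap gHg^{-1}|\ge\varepsilon^\eta v$. Counting in $G_c^6$ shows that $G_c^2$ meets at most $\varepsilon^{-2\eta}$ left cosets of either group.

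So $H\cap gHg^{-1}$ is $3\eta$-large. For small $\eta$ it has the same Hirsch length as $H$, and therefore has finite index in both groups. Replacing $\eta$ by $\eta/2$ finishes the proof. ∎

## § 4. Localized forms.

**4.0.** On the $(p,0)$-forms of $\widetilde X$, $0\le p\le n$, let $D=\partial+\partial^*$. Its square is the Dolbeault Laplacian. Put
$$R_\lambda=\lambda^2(D^2+\lambda^2)^{-1},\qquad S_\lambda=\lambda D(D^2+\lambda^2)^{-1}.$$

**4.1. Lemma.** *Let $W=(w+\sqrt\varepsilon)^\theta$, with $\theta>0$ a small constant. Then*
$$\int W^{-1}|\partial W\wedge\beta|^2\le C\theta\int W\big(|D\beta|^2+\sqrt\varepsilon\,|\beta|^2\big).\tag{7}$$
*For $\lambda\ge\varepsilon^{1/4}$, the operators $R_\lambda$ and $S_\lambda$ are uniformly bounded on $L^2(W)$ and on $L^2(W^{-1})$.*

**Proof.** For $\beta$ of degree $p<n$, let $T_\beta$ be the multiple of $\beta\wedge\bar\beta\wedge\omega^{n-p-1}$ such that $i\eta\wedge\bar\eta\wedge T_\beta=|\eta\wedge\beta|^2dV$. Siu's $\partial\bar\partial$-Bochner formula [B] reads
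$$dd^cT_\beta=\big(|\bar\partial\beta|^2+|\partial\beta|^2-|\partial^*\beta|^2-2\operatorname{Re}\langle\partial^*\partial\beta,\beta\rangle\big)\,dV .$$
Integration against $W$ gives
$$-\int dd^cW\wedge T_\beta\le\int W\big(|\partial\beta|^2+|\partial^*\beta|^2\big)+2\int|\partial\beta|\,|\partial W\wedge\beta| .$$
On the other hand,
$$-dd^cW\ge(2\theta W)^{-1}\,i\partial W\wedge\bar\partial W-\theta\sqrt\varepsilon\,W\omega .$$
This proves (7) in each degree. For mixed degrees, the cross term $\langle W\partial\beta,\partial^*\beta\rangle=-\langle\partial W\wedge\beta,\partial^*\beta\rangle$ is absorbed when $\theta$ is small.

Suppose that $(D\pm i\lambda)\beta=g$. The imaginary part of $\langle g,W\beta\rangle$, together with (7), gives
$$\lambda\|\beta\|_W\le\|g\|_W+C\sqrt\theta\,\big(\|g\|_W+\lambda\|\beta\|_W\big).$$
So $\lambda(D\pm i\lambda)^{-1}$ is bounded on $L^2(W)$, and by duality on $L^2(W^{-1})$. ∎

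The proof applies unchanged to translates of $w$, and to the lift of the extremal function of an intermediate Galois covering.

**4.2. Definition.** *The degree $p$ is* localized *if there are $(p,0)$-forms $\beta$ with $\|\beta\|=1$, with $\|D\beta\|$ negligible, and with $\int w|\beta|^2$ appreciable.*

This property survives the rescaling of 2.3.

**4.3. Lemma.** *If $p$ is localized, one can choose $\beta$ in a spectral subspace $|D|\le\varepsilon^a$, $a>0$, with negligible mass outside $F_cB$ for every $c>0$.*

We call such a form *concentrated*.

**Proof.** Take $\beta$ as in 4.2. Take a negligible $\lambda\ge\varepsilon^{1/4}$ with $\|D\beta\|\le\lambda^2$, and put $\beta_1=R_\lambda(W\beta)$. Then $\langle\beta_1,\beta\rangle$ is appreciable, $\|D\beta_1\|\le C\lambda$, and $\int W^{-1}|\beta_1|^2\le C$.

Project $\beta_1$ to $|D|\le\sqrt\lambda$ and normalize. The result is bounded, and has negligible mass on $\{w\le\varepsilon^{c/2}\}$. Conclude by (3). ∎

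Let $V$ be the flat bundle on $X$ with fibre $\ell^2(\Gamma)$. By elliptic regularity, a concentrated form is an almost holomorphic section of $\Omega^p\otimes V$, and $\partial\beta$ is negligible.

**4.4. Proposition.** *Let $\beta$ be concentrated. Let $\Gamma'$ be an infinite quotient of $\Gamma$ for which the sequence is regular, and let $Q'$ and $m'$ be the objects of 2.4 for $\Gamma'$. Then, on a set of appreciable measure in $X$, the first $m'$ eigenvalues of $Q'$ are appreciable, and its corresponding unit eigencovectors $\eta_j$ have $\eta_j\wedge\beta$ negligible.*

**Proof.** We use primes for the objects attached to $\Gamma'$. By extremality, $w$ is at most the lift of $w'$. So $F_c$ maps into $F'_c$. For every $\gamma\in\Gamma'$, (7) gives
$$\int_{\widetilde X}|\partial(\gamma w')\wedge\beta|^2=O(\varepsilon^\kappa),$$
with $\kappa>0$ fixed. Only the elements of $(G'_c)^2$ contribute to $Q'$ on $F_cB$. Choose $c$ so that they number at most $\varepsilon^{-\kappa/2}v'$, and sum.

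The complement of $F_cB$ and the exceptional set of 2.4 carry negligible mass. Hence
$$\int_X\sum_j\min(q'_j,1)\,|\eta_j\wedge\beta|^2$$
is negligible. The proposition follows from the definition of $m'$. ∎

For orthonormal covectors $\eta_1,\dots,\eta_j$ and a vector-valued $p$-form $\beta$, one has
$$\sum_{i\le j}|\eta_i\wedge\beta|^2\ge(j-p)\,|\beta|^2.\tag{8}$$
Taking $\Gamma'=\Gamma$, we see that *every localized degree is at least $m$*.

## § 5. Existence of localized forms.

**5.1. Lemma.** *Suppose that the degree $p$ is not localized along any subsequence. For all $a,K>0$ there is $J$ with the following property.*

*Let $w_*\le w$ be smooth and constant outside a compact set, with $dd^cw_*\le\varepsilon\omega$ and $w_*\geq-\varepsilon$. Let $t$ be appreciable. Let $f$ be an $(n,n-p)$-form on $\{w_*>t\}$ with $\|f\|\le1$ and $\|\bar\partial f\|\le\varepsilon^{K+1}$. Then there is a form $g$ on $\widetilde X$, equal to zero if $p=n$, such that*
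$$\|g\|_{W^{1,2}}\le\varepsilon^{-a},\qquad\|f-\bar\partial g\|_{L^2(w_*>Jt)}\le\varepsilon^K .$$

**Proof.** We may assume $a\le1/4$. Let $\Pi$ be the spectral projector of the Laplacian $\Box$ for $[0,\varepsilon^a]$. The Hodge star identifies $(n,n-p)$-forms with $(p,0)$-forms. So the hypothesis gives $\|w^{1/2}\Pi\|\le\varepsilon^{2\kappa}$ for some $\kappa>0$.

Take $0<b<\min(\kappa/2,a/4)$ and put $L=b\ell$. Let $\phi$ be a regularized maximum of $-w_*/t$ and $-4$, and put $\psi=L\phi+e^\phi$. Then $\psi\le C$ and
$$dd^c\psi\ge e^{-4}\,i\partial\phi\wedge\bar\partial\phi-\varepsilon^{4/5}\omega .$$
Let $\chi=\chi(\phi)$ equal $0$ for $\phi\ge-1$ and $1$ for $\phi\le-2$. Put $M=\|f\|+\varepsilon^{-1}\|\bar\partial f\|$.

Apply the Bochner–Kodaira inequality with weight $e^{-\psi}$ to the $\bar\partial$-closed part of a test form $\alpha$ ([D], ch. VIII). It gives
$$|\langle\bar\partial(\chi f),\alpha\rangle_\psi|\le Ce^LM\big(\|\bar\partial^*\alpha\|_\psi^2+\varepsilon^{4/5}\|\alpha\|_\psi^2\big)^{1/2}.$$
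By Hahn–Banach,
$$\bar\partial(\chi f)=\bar\partial h_1+\varepsilon^{2/5}h_2,\qquad \|h_i\|_\psi\le Ce^LM .$$
The global form $f_1=\chi f-h_1$ thus satisfies
$$\|f_1\|\le Ce^LM,\qquad\|\bar\partial f_1\|\le C\varepsilon^{2/5}e^LM,\qquad\|f-f_1\|_{L^2(w_*>3t)}\le Ce^{-L/2}M .$$

Put $g=\bar\partial^*\Box^{-1}(1-\Pi)f_1$. Then $\|g\|_{W^{1,2}}\le C\varepsilon^{-3a/4}M$, and
$$f_1-\bar\partial g=\Pi f_1+\bar\partial^*\Box^{-1}(1-\Pi)\bar\partial f_1 .$$
It follows that $\|f-\bar\partial g\|_{L^2(w_*>3t)}\le\varepsilon^{b/3}M$. Replacing $f$ by $f-\bar\partial g$ does not change $\bar\partial f$. A bounded number of repetitions proves the lemma. ∎

**5.2. Theorem.** *Along a subsequence of any regular sequence, the degree $m$ is localized.*

**Proof.** Suppose not. By 4.4, Lemma 5.1 then applies to every $p\le m$.

Consider the partition of unity $\rho_\gamma=\gamma\zeta/\sum_gg\zeta$. Its denominator is at least $v$. A *simplex* is a tuple $\varsigma=(\gamma_0,\dots,\gamma_p)$ for which the supports of the $\rho_{\gamma_i}$ meet. For an equivariant cochain $f=(f_\varsigma)$ of $(n,n-p)$-forms, put
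$$I_p(f)=\int_X\sum_\varsigma\rho_{\gamma_0}\,\bar\partial\rho_{\gamma_1}\wedge\dots\wedge\bar\partial\rho_{\gamma_p}\wedge f_\varsigma .$$
Let $\check\delta$ be the Čech coboundary. Since $\sum\rho_\gamma=1$, Stokes' formula gives
$$\pm I_p(\bar\partial g)=I_{p+1}(\check\delta g)=\int_X\sum_\varsigma\bar\partial\rho_{\gamma_0}\wedge\dots\wedge\bar\partial\rho_{\gamma_p}\wedge g_\varsigma .\tag{9}$$

Write $\lesssim$ for inequality up to a moderate factor. By (4), there are $\lesssim v^p$ simplices with $\gamma_0=1$. The vector $(\bar\partial\rho_\gamma)$ is obtained from $(\bar\partial(\gamma\zeta))$ by a matrix of norm $\lesssim1/v$. Hence, by Cauchy–Binet,
$$\sum|\bar\partial\rho_{\gamma_1}\wedge\dots\wedge\bar\partial\rho_{\gamma_p}|^2\lesssim v^{-p}\sigma_p(Q).\tag{10}$$
As $\sum\rho_\gamma^2\le1/v$, it follows that
$$|I_p(f)|\lesssim v^{-1/2}\max_\varsigma\|f_\varsigma\|,\tag{11}$$
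where each norm is taken on the common support.

Let $w_\varsigma$ be a regularized minimum of the $\gamma_iw$. Start with the cochain $f^0_\gamma=\omega^n$ on $\{\gamma w>t\}$, where $t$ is a small constant multiple of $\tau$. Its norm is $\lesssim v^{1/2}$ by (3), and $I_0(f^0)=\int_X\omega^n$.

Given $f^p$, apply 5.1 with $w_*=w_\varsigma$ to each simplex with $\gamma_0=1$. Extend the resulting forms $g^p_\varsigma$ equivariantly, and put $f^{p+1}=\check\delta g^p$. Since $\check\delta f^p=0$, we have $\bar\partial f^{p+1}=\check\delta(\bar\partial g^p-f^p)$. So the process continues, provided that the accuracies $K$ are chosen in the order $p=m,\dots,0$.

By (9) and (11), for any prescribed $a>0$ we obtain
$$\int_X\omega^n=\pm I_{m+1}(\check\delta g^m)+o(1),\qquad\|g^m_\varsigma\|_{W^{1,2}}\le\varepsilon^{-a}v^{1/2}.$$
If $m=n$, then $g^m=0$, which is absurd.

If $m<n$, the function $(\sum_\varsigma|g^m_\varsigma|^2)^{1/2}$ on $X$ has $W^{1,2}$ norm $\lesssim\varepsilon^{-a}v^{(m+1)/2}$. By Sobolev's inequality, the same bound holds in some $L^{2+c}$. Then (5), (9) and (10) give
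$$|I_{m+1}(\check\delta g^m)|\lesssim\varepsilon^{\kappa-a},$$
with $\kappa>0$ independent of $a$. This is absurd for $a<\kappa$. ∎

**5.3. Corollary.** *Suppose $m<n$. There are a concentrated $m$-form $\beta$, an ample bundle $A$, and an almost holomorphic section $s$ of $A\otimes V$ with $\sup|s|=1$, having the following properties.*

*a) Regard $s$ as a section of $A$ on $\widetilde X$. For every $c>0$, the sum $\sum_{\gamma\notin F_c}|s(\gamma x)|^2$ is negligible on compact sets.*

*b) Outside a negligible set, there is an $m$-dimensional subspace of $T^*_xX$ negligibly close to the covectors of $s$ and to any unit covectors $\eta$ with $\eta\wedge\beta$ negligible. In particular $s$ has rank at most $m$.*

**Proof.** Take $\beta$ from 5.2 and 4.3. By 4.4, on a set of appreciable measure, $\beta$ is negligibly close to the product of $\eta_1\wedge\dots\wedge\eta_m$ and a vector of $V$. Its $2\times2$ minors are therefore negligible everywhere, by 1.2 a).

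Embed $\Omega^m$ in a sum of copies of $A$. Let $s$ be a largest component of $\beta$, normalized. Property a) follows from 4.3.

Where $|s|\ge\varepsilon^c$, with $c$ small, we have $\beta=\nu\otimes s$ up to a negligible error, with $|\nu|\ge1/C$. Differentiate the minors and use the fact that $\partial\beta$ is negligible. This shows that $s\wedge\nabla s\wedge\nu$ is negligible. Thus all the covectors in b) have negligible product with $\nu$. By (8), the hermitian form $|\eta\wedge\nu|^2/|\nu|^2$ has at most $m$ eigenvalues below $1/(m+1)$. ∎

**5.4. Proposition.** *If alternative (a) of the Theorem fails, some degree $p<n$ is localized along some sequence.*

**Proof.** A nonzero $L^2$ holomorphic $p$-form localizes the degree $p$. So we may assume that there is none in any degree. By 5.2, we may also assume that the degree $n$ is localized, by a form $\beta$ with $\|D\beta\|\le\varepsilon^{2a}$ and $a\le1/4$.

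The form $R_\lambda^2\beta$ is negligibly close to $\beta$ for $\lambda=\varepsilon^a$, and tends to $0$ as $\lambda\to0$. Moreover,
$$\lambda\,\partial_\lambda R_\lambda^2=4S_\lambda R_\lambda S_\lambda .$$
Hence, for some $\lambda\le\varepsilon^a$, the quantity $(\log\lambda)^2\,\|w_\varepsilon^{1/2}S_\lambda R_\lambda S_\lambda\beta\|$ is appreciable.

Put $\varepsilon'=\lambda^{1/a}\le\varepsilon$ and $\beta'=R_\lambda S_\lambda\beta$. This form has degree $n-1$, with $\|\beta'\|\le1$ and $\|D\beta'\|\le\lambda$. Since $w_\varepsilon\le w_{\varepsilon'}$, Lemma 4.1 at scale $\varepsilon'$ shows that $\int(w_{\varepsilon'}+\sqrt{\varepsilon'})^\theta|\beta'|^2$ is appreciable for $\varepsilon'$. So is $\int w_{\varepsilon'}|\beta'|^2$, by Hölder's inequality. ∎

## § 6. Reduction to an amenable group.

**6.0.** Let $Z$ be a projective manifold of dimension $d$. Let $\Phi$ be an equivariant map on its universal covering, of one of two kinds:

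- a holomorphic map to a Hilbert space with an affine unitary action;
- the map to $\mathbb P(V)$ defined by a nonzero holomorphic section of $A\otimes V$.

Above a Zariski open set $Z^0$, the map $\Phi$ has constant rank $r$. The germs of its image form a connected Kähler manifold $M$ of dimension $r$, on which $\pi_1(Z)$ acts by isometries. The group $\operatorname{Isom}(M)$ is a Lie group acting properly (Myers–Steenrod). Let $\mathcal G$ be the closure in it of the image of $\pi_1(Z)$, and $\mathcal G_0$ the identity component of $\mathcal G$.

**6.1. Lemma.** *If $\mathcal G_0=1$, the leaves of $\ker d\Phi$ define a rational fibration of $Z$. The fundamental group of its general fibre has finite image in $\mathcal G$.*

**Proof.** The leaves are the components of the fibres of $Z^0\to M/\mathcal G$, so they are closed in $Z^0$. The pullback $\Theta$ of the Kähler form of $M$ is smooth on a modification of $Z$. Hence $\int\Theta^r\wedge\omega^{d-r}<\infty$.

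By Fubini's theorem, almost every leaf has finite volume. By Bishop's theorem [Bi], its closure is algebraic. As the Chow variety has countably many components, these closures are the fibres of a rational map. Finally, the fundamental group of a leaf fixes a point of $M$. ∎

**6.2.** For a quotient $\Gamma'$ of $\pi_1(X)$, recall the *$\Gamma'$-reduction* $\varphi:X\dashrightarrow Y$ of [C] and [K]. Its general fibre $Z$ has finite group $\Gamma'_Z$, and every subvariety with this property through a very general point lies in a fibre.

**6.3. Proposition.** *Suppose that $\Gamma'\ne1$ has no nontrivial amenable normal subgroup. Then $m(\Gamma')\ge\dim Y$ along every regular sequence.*

**Proof.** We may assume $m(\Gamma')<n$. Take an ultralimit of the sections given by 5.3 for $\Gamma'$. It is a nonzero holomorphic section with coefficients in an ultrapower of $\ell^2(\Gamma')$. It defines a map $\Phi$ of rank at most $m(\Gamma')$. Elements of the group ring have the same operator norm in the ultrapower as in $\ell^2(\Gamma')$.

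The kernel of $\Gamma'\to\mathcal G$ fixes a line, so it is amenable by Kesten's criterion.

Suppose that $\mathcal G_0$ is not solvable. By [BG], every dense subgroup of a connected nonsolvable Lie group contains a dense free subgroup. So $\Gamma'$ contains a free pair $g,h$ whose images are arbitrarily close to the identity. These two elements almost fix a line. For suitable complex numbers $z,z'$ of modulus one, the operator
$$zg+\bar zg^{-1}+z'h+\bar z'h^{-1}$$
then has norm close to $4$. But its norm in the regular representation is $2\sqrt3$.

Hence $\mathcal G_0$ is solvable. Its inverse image in $\Gamma'$ is amenable and normal, so it is trivial. Thus $\Gamma'$ embeds discretely in $\operatorname{Isom}(M)$, and 6.1 gives $\dim Y\le\operatorname{rank}\Phi$. ∎

**6.4.** Assume from now on that alternative (a) fails. Let $\Gamma'$ be the quotient of $\Gamma$ by its largest amenable normal subgroup. By 5.4 and 2.3, there is a sequence with a localized degree less than $n$ which is regular for $\Gamma$, and also for $\Gamma'$ if $\Gamma'\ne1$. Then $m<n$. Fix $\beta$ and $s$ as in 5.3.

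A *test variety* is a projective manifold $Z$, with a morphism to $X$ which is generically finite onto its image, such that:

- the image $N$ of $\pi_1(Z)$ in $\Gamma$ is amenable;
- along a subsequence, $s|_Z$ has appreciable supremum and rank less than $\dim Z$.

**6.5. Proposition.** *A desingularization of almost every fibre of the $\Gamma'$-reduction is a test variety.*

**Proof.** The fibre groups are amenable. If $\Gamma'=1$, then 5.3 suffices. Assume $\Gamma'\ne1$.

The lifts of general fibres to the $\Gamma'$-covering are compact and of bounded volume, hence of bounded diameter. On such a lift, of dimension $e\geq 1$,
$$\int i\partial w'\wedge\bar\partial w'\wedge\omega^{e-1}=\int(1-w')\,dd^cw'\wedge\omega^{e-1}\le C\varepsilon .$$
The number of lifts meeting $\operatorname{supp}\zeta'$ is a moderate multiple of $v'$. So, outside a negligible set, $Q'$ is negligible on the tangent spaces of the fibres.

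By 6.3, $Q'$ has $\dim Y$ appreciable eigenvalues on the set given by 4.4. The corresponding eigencovectors therefore span the conormal space of the fibre, up to a negligible error. By 4.4 and 1.2 a), $\varphi^*\eta\wedge\beta$ is negligible for every rational $1$-form $\eta$ on $Y$, after twisting by its poles. Now apply 5.3 b) and 1.4. ∎

## § 7. The amenable case.

**7.0. Conventions.** Let $Z$ be a test variety of dimension $d$, and $\widetilde Z$ its covering with group $N$. The symbols $\omega$ and $B$ now refer to $Z$. Multiplying $s$ by a fixed section and a moderate scalar, we may assume that $A$ is ample on $Z$ and that $\sup|s|=1$. Let $r<d$ be the rank of $s$.

Choose $x_0\in B$ with $|s(x_0)|=1$, and a unit vector $y\in\ell^2(\Gamma)$ spanning the line of $s(x_0)$. Put
$$P_c=\Big\{\gamma\in N:\ \sup_{\gamma B}|\langle s,y\rangle|\ge\varepsilon^c\Big\}.$$
By 5.3 a), for every $c'>0$ there is $c>0$ such that
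$$P_c\subset G_{c'}^2 .\tag{12}$$
Fix $c_1>0$ with $|P_{c_1}|\le\varepsilon^{-n-1}$.

**7.1.** Proposition 9.1 gives a modification $\mu:Z_\varepsilon\to Z$ on which $s$ is, up to a negligible error, the product of a scalar section and a section $s'$ of norm $1$. Let $\Theta$ be the pullback of the Fubini–Study form by $s'$, normalized to have integral class. Put
$$T=\Theta^r\wedge\mu^*\omega^{d-r-1},\qquad\alpha=\mu_*[T],\qquad J(\eta)=s\wedge\Lambda^r\nabla s\wedge\eta .$$
The form $T$ is closed and moderate. It is positive up to a negligible error.

The class $\alpha$ is integral and of type $(d-1,d-1)$. Since $\mu^*A-[\Theta]$ is effective, $\alpha\cdot\omega\le A^r\cdot\omega^{d-r}+o(1)$. So *we may assume that $\alpha$ is independent of $\varepsilon$*.

Where $|s|\ge\varepsilon^c$, with $c$ small, $T\wedge i\eta\wedge\bar\eta$ is negligibly close to a constant multiple of $|s|^{-2r-2}|J(\eta)|^2dV$. The remaining part of $Z_\varepsilon$ has negligible volume. Hence the integral of $T\wedge i\eta\wedge\bar\eta$ over a cell is negligible when $\eta$ is bounded and $J(\eta)$ is negligible. Moreover, there is $c_0>0$ such that, for bounded $\eta$,
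$$T\wedge i\eta\wedge\bar\eta\ge C^{-1}|J(\eta)|^2dV-O(\varepsilon^{2c_0}),\qquad d|\langle s',y\rangle|^2\wedge T=O(\varepsilon^{2c_0}).\tag{13}$$
The second estimate holds because $s'$ has rank $r$.

**7.2. Lemma.** *Let $\varpi\ne0$ be a closed semipositive $(1,1)$-form on $Z$ whose kernel is generically the tangent space to the fibres of a rational fibration. If $\alpha\cdot\varpi=0$, then almost every fibre gives a test variety.*

We call such a fibration *null*.

**Proof.** By (13), $J(\eta)$ is negligible for the unit conormal vectors $\eta$ on a general small ball. Outside a negligible set, these vectors and the covectors of $s$ are thus negligibly close to a space of dimension $r<d$. Apply 1.4. ∎

The next lemma adapts the transport proof of the Sobolev inequality.

**7.3. Lemma.** *Let $c>0$ be small enough. Let $f:\widetilde Z\to\mathbb R^k$ be pluriharmonic, with $|df|\le1$ within distance $1$ of $P_{c_1}B$. Suppose that, for at least half of the $\gamma\in P_c$,*
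$$\int_{\gamma B}|J(\partial\langle f,e\rangle)|^2$$
*is appreciable, uniformly in $\gamma$ and in the unit vector $e$. Then $f(P_cB)$ cannot be covered by $\varepsilon^{-kc_0}$ unit balls.*

**Proof.** Suppose that $M$ unit balls cover it. Brenier's theorem [Br] gives a convex $1$-Lipschitz function whose Hessian determinant is at least $1/M$ almost everywhere on these balls. Convolve it with a multiple of $e^{-|x|}$.

The resulting convex function $\phi$ has bounded gradient and Hessian. Its Hessians at points a bounded distance apart are comparable. By concavity of $\det^{1/k}$, its Hessian determinant is at least $1/(CM)$ on $f(P_cB)$.

By 1.2 b), $|\langle s',y\rangle|\ge\varepsilon^{Cc}$ above three quarters of each cell of $P_c$. Let $\vartheta=\chi_0(\varepsilon^{-2Cc}|\langle s',y\rangle|^2)$. By the monomial description in 9.1, the support of $\vartheta$ lies above points within distance $1$ of $P_{C'c}B$. Stokes' formula gives
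$$\int\vartheta\,T\wedge dd^c(\phi\circ f)=-\int d\vartheta\wedge T\wedge d^c(\phi\circ f).$$

By 1.2 b) again, the integrals in the hypothesis remain appreciable after inserting $\vartheta$. Use (13) and the arithmetic–geometric mean inequality on these cells. Up to a moderate factor, we obtain
$$M^{-1/k}\,|P_c|\le\varepsilon^{2c_0-2Cc}\,|P_{C'c}| .$$
The exponent of $|P_c|$ has a limit as $c\to0$. So $M>\varepsilon^{-kc_0}$ for small $c$. ∎

**7.4. Lemma.** *Let $N$ be finitely generated and amenable. There is a finite index subgroup $N_1$, depending only on $N$ and $h_0$, with the following property.*

*Let $H\subset N$ be commensurated, finitely generated and virtually nilpotent, of Hirsch length at most $h_0$. Suppose that no nonzero homomorphism $N_1\to\mathbb R$ vanishes on $H\cap N_1$. Then a finite index subgroup of $H$ lies in a nilpotent normal subgroup of $N$.*

**Proof.** The group $N$ acts on the rational Lie algebra of a torsion-free nilpotent subgroup $H_0$ of finite index in $H$. The image is virtually solvable by the Tits alternative. By the theorems of Jordan and Mal'cev [W], a subgroup of index bounded in terms of $h_0$ is triangular over $\overline{\mathbb Q}$. Let $N_1$ be the intersection of all subgroups of $N$ of at most this index.

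The group $H_0$ acts unipotently. So, for each diagonal character $\lambda$ and each absolute value of $\overline{\mathbb Q}$, the homomorphism $\log|\lambda|$ vanishes on $H\cap N_1$. It is therefore zero. By Kronecker's theorem, a normal subgroup $N_2$ of finite index acts unipotently.

If $H$ is infinite, a nonzero fixed vector gives an element of infinite order in $H\cap N_2$ with a power that is central in $N_2$. Divide by that power and repeat. We find that a finite index subgroup of $H$ lies in the $h_0$-th term of the upper central series of $N_2$. ∎

**7.5. Proposition.** *If $N$ is not virtually nilpotent, the covering of $Z$ defined by some finite index subgroup of $N$ has a null fibration.*

**Proof.** All objects of 7.1 lift to these coverings. Suppose that none of the coverings has a null fibration.

*Step 1. Characters.* Let $Z'$ correspond to a finite index subgroup $N'$. The class $\alpha$ defines a rational semipositive form on $H^1(Z')$. A nonzero kernel would define a quotient of the Albanese variety, hence a null fibration. So the form is definite.

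Let $H$ be given by 3.1 with $\eta$ small. We claim that, for small $\varepsilon$, no nonzero homomorphism $N'\to\mathbb R$ vanishes on $H\cap N'$. Otherwise, represent one by a pluriharmonic function $f$ with $\sup|df|=1$. By definiteness, $J(\partial f)$ is not negligible. By (12), $f(P_cB)$ is covered by $O(\varepsilon^{-\eta})$ unit intervals. This contradicts 7.3.

*Step 2. A quotient without linear representations.* Let $N_0$ be generated by all nilpotent normal subgroups of $N$. It is locally nilpotent by Fitting's theorem. Since $N$ is not virtually nilpotent, $\Lambda=N/N_0$ is infinite.

By Step 1 and 7.4, $H\cap N$ has finite image in $\Lambda$ when $\eta$ and $\varepsilon$ are small. By Step 1 again, no finite index subgroup of $\Lambda$ maps nontrivially to $\mathbb R$. Since $\Lambda$ is amenable, the Tits alternative shows that *every finite-dimensional linear image of $\Lambda$ is finite*.

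The group $\Lambda$ does not have property (T). By Shalom's theorem [Sh], it has nonzero reduced first cohomology in some orthogonal representation $\mathcal H$. Hodge theory on $Z$ gives a nonconstant pluriharmonic map $f:\widetilde Z\to\mathcal H$, equivariant for an affine isometric action of $\Lambda$. Any such map to a finite-dimensional space is constant, because it descends to a finite covering of $Z$.

*Step 3. The form $\varpi=i\langle\partial f\wedge\bar\partial f\rangle$ satisfies $\alpha\cdot\varpi=0$.* Consider the quadratic form on $\mathcal H$
$$q(e)=\int_B|J(\partial\langle f,e\rangle)|^2 .$$
Suppose that it has $k$ appreciable eigenvalues. By equivariance, the corresponding form on every cell has the same eigenvalues.

Compose $f$ with $k$ independent standard Gaussian linear functionals, and divide by $\ell$. The bound $|df|\le1$ of 7.3 then holds with probability tending to $1$, as only $O(\varepsilon^{-n-1})$ cells are involved. On each cell, the Gaussian matrix on the top $k$ eigenvectors has least singular value at least a fixed positive constant, with probability at least $9/10$. So some realization satisfies the hypotheses of 7.3. It follows that $kc_0\le n+1$.

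Thus the appreciable eigenspaces of $q$ span a space $\mathcal H_\varepsilon$ of fixed finite dimension, and $q$ is negligible on $\mathcal H_\varepsilon^\perp$. By 1.2 b), $q(ge)$ is negligible for unit vectors $e\in\mathcal H_\varepsilon^\perp$ and fixed $g\in\Lambda$. So the projector on $\mathcal H_\varepsilon$ commutes with $g$ up to $o(1)$.

The projections of $f$ to $\mathcal H_\varepsilon$ therefore converge, after extraction, to an equivariant map to a finite-dimensional space. This map is constant by Step 2. Since the pushforward of $T$ has bounded mass, 7.1 gives, for each fixed $e\in\mathcal H$,
$$\int_BT\wedge i\partial\langle f,e\rangle\wedge\bar\partial\langle f,e\rangle\longrightarrow0 .$$
The values of $df$ on unit vectors over $\overline B$ form a compact set. Hence $\int T\wedge\varpi\to0$, which means $\alpha\cdot\varpi=0$.

*Step 4. The kernel of $\varpi$ defines a fibration.* Apply 6.0 to a holomorphic primitive $\Phi$ of $\partial f$. The elements of $\mathcal G$ extend to affine unitary maps of the closed affine span of its image.

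The translations in $\mathcal G$ form a closed normal subgroup. Its Lie algebra is a finite-dimensional $\Lambda$-invariant subspace of the closed span of the values of $\partial f$. By Step 2, $\partial f$ is orthogonal to this subspace, which is therefore zero. So the translations form a discrete normal subgroup, and they commute with $\mathcal G_0$.

The kernel of $\pi_1(Z)\to\Lambda$ acts by translations. The adjoint action on $\mathcal G_0$ thus factors through $\Lambda$, and has finite image.

For $g\in\mathcal G_0$, the difference $g\Phi-\Phi$ is then a holomorphic section of a flat unitary bundle on a finite covering of $Z$. By the maximum principle it is constant, so $g$ is a translation. Hence $\mathcal G_0=1$. By 6.1 and Step 3, $Z$ has a null fibration. This is a contradiction. ∎

## § 8. Nonvanishing theorem.

**8.0.** Call a variety *nilpotently covered* if its positive-dimensional subvarieties with virtually nilpotent group are not all contained in a countable union of proper subvarieties. This property is unchanged by modifications, and by the finite coverings used in § 7. It holds for the total space of a fibration if it holds for almost every fibre.

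**8.1. Proof of the Theorem.** Suppose that (a) fails. We show by induction on the dimension that every test variety $Z$ is nilpotently covered. If $N$ is virtually nilpotent, take $Z$ itself. Otherwise, 7.5 and 7.2 fibre a finite covering of $Z$ by test varieties of smaller dimension, and the induction applies. By 6.5, $X$ is nilpotently covered.

So $X$ has a covering algebraic family of positive-dimensional subvarieties $Z$ with $\Gamma_Z$ virtually nilpotent. The fundamental group of the smooth part of this family has image of finite index in $\Gamma$, and this image normalizes $\Gamma_Z$.

Hence there is a normal subgroup $\Gamma_0$ of finite index in $\Gamma$, and a nilpotent subgroup of finite index in $\Gamma_Z$ which is normal in $\Gamma_0$. By Fitting's theorem, the finitely many conjugates of the latter generate a finitely generated nilpotent normal subgroup $\Gamma_1$ of $\Gamma$. The $\Gamma/\Gamma_1$-reduction has fibres of positive dimension, and their groups are virtually contained in $\Gamma_1$. This is (b).

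Finally, the $L^2$ harmonic $(n,q)$-forms correspond, by the Hodge star, to the $L^2$ holomorphic $(n-q)$-forms. When the only such forms have degree $n$, Atiyah's theorem gives
$$\chi(X,K_X)=\dim_\Gamma H^0_{(2)}(\widetilde X,K_{\widetilde X}).$$
This justifies the last assertion of (a). ∎

**8.2. Corollary.** *Let $\Gamma$ be a generically large quotient of $\pi_1(X)$ with no normal subgroup isomorphic to $\mathbb Z^k$, $k\ge1$. Then $\widetilde X$ carries a nonzero $L^2$ holomorphic $n$-form, $\chi(X,K_X)>0$, and $X$ is of general type.*

**Proof.** If (a) failed, the group $\Gamma_1$ above would be infinite. Its centre would contain a nontrivial characteristic free abelian subgroup of finite rank. So (a) holds. On a generically large covering, a nonzero $L^2$ holomorphic $n$-form makes $K_X$ big, by the Poincaré series argument of Gromov and Kollár ([K], ch. 13). ∎

**8.3. Remark.** Alternative (b) is needed even for varieties of general type, as the example of [EL] shows. The two alternatives are not exclusive: both hold for a smooth ample divisor in an abelian threefold. We do not prove that the fibres in (b) can be chosen generically finite over abelian varieties, up to étale covering, when (a) fails.

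## § 9. Appendix: removal of base points.

**9.0.** A *moderate atlas* on a family of compact manifolds consists of a moderate number of unit polydisc charts, whose half-size polydiscs cover, and whose transition maps have moderate derivatives. All estimates on $Z_\varepsilon$ refer to such an atlas.

**9.1. Proposition.** *Let $s$ be an almost holomorphic section of $A\otimes V$ on a projective manifold $Z$ of dimension $d$, with $\sup|s|=1$. After extraction, there exist:*

- *projective manifolds $Z_\varepsilon$ with a moderate atlas, and birational morphisms $\mu:Z_\varepsilon\to Z$ with moderate derivatives;*
- *effective divisors $E$, given in the charts by monomials of bounded degree;*
- *almost holomorphic sections $s'$ of $\mu^*A(-E)\otimes V$, of norm $1$ for a metric with moderate derivatives;*

*such that $\mu^*s-1_E\,s'$ is negligible, where $1_E$ is the canonical section of $\mathcal O(E)$. The section $s'$ has the same rank as $s$.*

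**Proof.** *Step 1. Two finite-dimensional linear systems.* On a coordinate ball, solving $\bar\partial$ shows that $s$ is negligibly close to a holomorphic map. For small $c$, the function $\psi=|s|^2+\varepsilon^c$ is thus locally comparable to $|f|^2$, where $f$ is a holomorphic map to a finite-dimensional space. Also, $\log\psi$ is $C$-psh.

Fix a sufficiently ample bundle $A_0$. For $k=d+1,\,d+2$, let $b_k$ be the Bergman function of $H^0(Z,A_0)$ for the norm $\int|g|^2\psi^{-k}$, measured pointwise in a fixed smooth metric. By Hörmander's estimate with a logarithmic pole, $b_k$ is uniformly comparable to the corresponding Bergman functions of coordinate balls. By the Ohsawa–Takegoshi theorem, $b_k\ge\psi^k/C$.

By Skoda's division theorem [Sk], a local function $g$ can be written $g=f\cdot h$ with
$$\int|h|^2\psi^{-d-1}\le C\int|g|^2\psi^{-d-2}.$$
The constant does not depend on the number of components of $f$. This gives $b_{d+2}\le C\psi\,b_{d+1}$. Multiplication by linear combinations of the components of $f$ gives the reverse inequality.

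Diagonalize $b_k=\sum\lambda_j|g_j|^2$ in a basis which is orthonormal for a fixed norm. Let $\mathcal W_k$ be spanned by the $g_j$ with $\lambda_j$ appreciable, and let $|\mathcal W_k|^2$ be the sum of their squared pointwise norms. Up to moderate factors and negligible additive errors,
$$|s|\,|\mathcal W_{d+1}|\asymp|\mathcal W_{d+2}| .\tag{14}$$

*Step 2. A resolution.* The pair $(\mathcal W_{d+1},\mathcal W_{d+2})$ is a point $t_\varepsilon$ of a product of Grassmannians. Let $\mathcal S$ be minimal among the closed subvarieties whose distance to $t_\varepsilon$ is negligible along a subsequence. Move $t_\varepsilon$ to a nearest point of $\mathcal S$. This preserves (14). By minimality, the distance from $t_\varepsilon$ to any proper closed subvariety of $\mathcal S$ is appreciable.

Over a Zariski open subset $\mathcal S^0$, the two base ideals have a simultaneous log resolution. Let $Z_\varepsilon$ be its fibre at $t_\varepsilon$. Use algebraic coordinates adapted to the normal crossing divisor. By Łojasiewicz's inequality, the inverse radii of these charts, and the derivatives of their transition maps and local units, are bounded by powers of $1/\operatorname{dist}(t_\varepsilon,\mathcal S\setminus\mathcal S^0)$.

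We obtain a moderate atlas in which $|\mathcal W_{d+1}|\asymp|z^{a}|$ and $|\mathcal W_{d+2}|\asymp|z^{b}|$, up to moderate factors, for bounded multi-indices $a$ and $b$.

*Step 3. Division.* Take $c'>0$ small. By (14), $|s|\asymp|z^{b-a}|$ up to moderate factors wherever all $|z_j|\ge\varepsilon^{c'}$. Since $|s|\le1$, we have $b\ge a$. These monomials define $E$.

Apply Cauchy's formula on the circles $|z_j|=\varepsilon^{c'}$ to a holomorphic approximation of $\mu^*s$. It shows that the part not divisible by $z^{b-a}$ is negligible. The quotient $s'$ has moderate derivatives.

For every $c''<c'$, the norm $|s'|$ is appreciable where all $|z_j|\ge\varepsilon^{c''}$, provided $c''$ is small enough. By the derivative bound, it is appreciable everywhere. In the same way, the quotients differ negligibly on overlaps, and their rank is that of $s$. Glue them by a partition of unity and normalize the metric. ∎
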